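# Localization to all orders in the interaction in infinite chains with binary disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Néel quench in the infinite XXZ chain with random fields $\pm D$, where many-body localization has so far been inferred from simulations. For every $D>0$, however small, we prove that its two dynamical signatures survive for longer than any inverse power of the anisotropy $\Delta$. The time-averaged staggered magnetization stays near a positive plateau, and the entanglement entropy grows at most logarithmically. The asymptotic entanglement growth rate is smaller than any power of $\Delta$. No hypothesis on level statistics is used. The main step is a small-denominator estimate of every order for the Anderson model with a two-valued potential.

## I. Introduction

The stability of Anderson localization against interactions is commonly examined in the spin-1/2 chain
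$$
H=\sum_x\left(s^x_xs^x_{x+1}+s^y_xs^y_{x+1}+\Delta s^z_xs^z_{x+1}+D_xs^z_x\right). \tag{1}
$$
We take independent fields $D_x=\pm D$ with equal probabilities. Such fields can be stored in static ancilla spins, so that one translation-invariant evolution contains the whole disorder average [2]. Enss, Andraschko and Sirker [1] used this to follow the Néel state of the infinite chain up to times of a few tens. They found a many-body localized (MBL) phase already at weak disorder. Later simulations found that binary disorder behaves anomalously [3], and in a related Ising chain that its apparent localization is transient [4].

The rigorous results on MBL do not cover this situation. The proofs of full localization [5,6] require strong disorder and a hypothesis of limited level attraction. The unconditional proof of subdiffusion [7] requires strong, continuously distributed fields. Long lifetimes are known when the hopping is weak compared with a non-resonant potential [8], and all-time bounds are known in fixed energy intervals above the ground state [9]. Direct comparison with the free dynamics reaches a fixed inverse power of the interaction [10].

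The closest earlier work is that of De Roeck, Huveneers and Prośniak [11]. They expanded a classical anharmonic chain around its Anderson modes and obtained lifetimes beyond every power of the anharmonicity, for disorder with a density. We follow their general strategy. Its small denominators are integer combinations of single-particle energies, which are usually controlled by integrating over a field [11,12]. With binary disorder this is impossible. Level spacings [13] and Poisson statistics [14] are known in that case, but we know of no estimate for the higher combinations.

In this work we prove such an estimate and apply it to the two observables of Ref. [1]. The initial state has its even sites up. By symmetry under a shift combined with a spin flip, the averaged staggered magnetization is $m_s(t)=\mathbb E\langle s_0^z(t)\rangle$. As in Ref. [1], $S_{\rm ent}(t)$ is the half-chain entanglement entropy of spins and ancillas together, each ancilla starting in an equal superposition of $\pm D$. It bounds the disorder-averaged entropy of the spins from above, because measuring the ancillas is a local operation. Our many-body estimates are uniform in the length of an open chain and therefore hold in the thermodynamic limit.

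At $\Delta=0$, the Jordan–Wigner transformation gives free fermions with
$$
(h\psi)(x)=\tfrac12[\psi(x-1)+\psi(x+1)]+D_x\psi(x).
$$
Almost surely $h$ has an orthonormal basis of real eigenfunctions $\phi_j$ with simple eigenvalues [15]. Define
$$
P_j=\sum_x(-1)^x\phi_j(x)^2,\qquad m_\infty(D)=\tfrac12\,\mathbb E\sum_j\phi_j(0)^2P_j^2 . \tag{2}
$$

**Theorem 1.** *Let $D>0$ and $p\ge1$. Then $m_\infty(D)>0$, and there are $C,c>0$, depending only on $D$ and $p$, such that the following bounds hold whenever $T\ge2$ and $|\Delta|\le T^{-1/p}$:*
$$
\left|\frac1T\int_t^{t+T}m_s(t')\,dt'-m_\infty(D)\right|\le Ce^{-c\sqrt{\ln T}}\qquad(0\le t\le T^p), \tag{3}
$$
$$
S_{\rm ent}(t)\le C\,(1+t/T)\ln T\qquad(\text{all }t\ge0). \tag{4}
$$

For example, $T=1/|\Delta|$ in (3) gives a plateau up to time $|\Delta|^{-p}$. Taking $T=t$ in (4) gives $S_{\rm ent}(t)\le 2C\ln t$ for $2\le t\le|\Delta|^{-p}$. Taking $T=|\Delta|^{-p}$ shows that $\limsup_{t\to\infty}S_{\rm ent}(t)/t$ vanishes faster than any power of $\Delta$.

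To state the single-particle input, let $h_\Lambda$ be the restriction of $h$ to an interval $\Lambda$ of $L$ sites. Write $(E_j,\phi_j)$ for its normalized eigenpairs, and let the *center* $x_j$ be a point where $|\phi_j|$ is largest.

**Theorem 2.** *For each $D>0$ there is $\mu>0$ with the following property. Given $n\ge1$ and $\epsilon>0$, there is $c>0$ such that, for large $L$ and with probability at least $1-e^{-c\sqrt L}$,*
$$
|\phi_j(x)|\le e^{\sqrt L-\mu|x-x_j|},\qquad |E_i-E_j|\ge e^{-\sqrt L}\quad(i\ne j), \tag{5}
$$
*and*
$$
\Big|\sum_j\kappa_jE_j\Big|\ge e^{-\epsilon L} \tag{6}
$$
*for every integer vector $\kappa\ne0$ with $\sum_j|\kappa_j|\le n$ that is supported on modes whose centers lie within $L/2$ of each other.*

The new part is (6). Its proof, in Appendices A–C, uses the fields in the tails of the eigenfunctions. Each short block of these fields has a fixed chance of breaking a resonance, and more distant blocks are too weak to restore it.

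## II. Decay of the order parameter

Fix $D$ and $p$, and set
$$
q=\lceil2p(p+4)\rceil,\quad K=\frac{40q(p+4)}{\mu},\quad L=\lceil K\ln T\rceil,\quad \delta=T^{-p-4}.
$$
Call an interval $\Lambda$ of $L$ sites *non-resonant* if (5) and (6) hold with $n=4q$ and $\epsilon=1/(4pqK)$. This depends only on the fields in $\Lambda$ and fails with probability at most $e^{-c\sqrt{\ln T}}$. We assume that $T$ is large, since (3) is trivial for bounded $T$. The constants $C,c$ may change from line to line.

Write $H=H_{\rm l}+b_-+H_\Lambda+b_++H_{\rm r}$, where $b_\mp$ are the bonds leaving $\Lambda$ on the left and right. Introduce Jordan–Wigner fermions inside $\Lambda$, with $c_x=\sum_j\phi_j(x)a_j$ and $n_j=a_j^\dagger a_j$. Up to a constant,
$$
H_\Lambda=H_0+\Delta V,\qquad H_0=\sum_jE_jn_j,\qquad V=\sum_xs_x^zs^z_{x+1}.
$$

Let $\Lambda$ be non-resonant. By (5) and the choice of $K$:

(L) Removing from $c_x$ any set of modes centered at least $L/(20q)-1$ from $x$ changes it by at most $\delta$ in norm.

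Consequently, suppose that an even polynomial $O$ in the mode operators contains only modes centered at least $L/5$ from an end $y$ of $\Lambda$. Then the bond $b$ attached at $y$ satisfies
$$
\|[O,b]\|\le C\delta\|O\|. \tag{7}
$$
Indeed, $O$ commutes with the part of $c_y$ formed from the other modes. The spin operators at $y$ are built from $c_y$, $c_y^\dagger$ and the fermion parity of $\Lambda$, and the parity commutes with $O$.

Appendix D proves the following.

**Proposition 3.** *Let $\Lambda$ be non-resonant and $|\Delta|\le T^{-1/p}$.*

*(i) For every mode centered at least $L/3$ from both ends there is an operator $\tau_j$ with $\|\tau_j-n_j\|\le2T^{-1/(2p)}$ and $\|[H,\tau_j]\|\le T^{-p-3}$.*

*(ii) There are Hermitian operators $X_\pm$ on $\Lambda$, depending on no fields outside $\Lambda$, such that $H_-=H_{\rm l}+b_-+X_-$ and $H_+=H_{\rm r}+b_++X_+$ satisfy $H=H_-+H_+$ and $\|[H_-,H_+]\|\le T^{-p-3}$.*

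*The plateau.* Center $\Lambda$ at the origin and suppose that it is non-resonant. Let $\mathcal J$ be the set of modes centered within $L/10$ of the origin. By (L),
$$
s_0^z+\tfrac12=\sum_{j\in\mathcal J}\phi_j(0)^2n_j+[H_0,Y]+O(\delta),\qquad 
Y=\sum_{i\ne j\in\mathcal J}\frac{\phi_i(0)\phi_j(0)}{E_i-E_j}a_i^\dagger a_j .
$$
Equation (5) gives $\|Y\|\le Le^{\sqrt L}=T^{o(1)}$. By (7), replacing $[H_0,Y]$ by $[H,Y]$ costs at most $C(L|\Delta|+\delta)\|Y\|$.

Consider any time window of length at least $T$ inside $[0,T^{p+1}]$. Since $[H,Y]$ is a time derivative, its average over the window is at most $2\|Y\|/T$. By Proposition 3(i), each $\langle n_j\rangle$ with $j\in\mathcal J$ stays within $CT^{-1/(2p)}$ of its initial value $(1+P_j)/2$. Here $P_j$ is computed in $\Lambda$. The window average of $\langle s_0^z\rangle$ is therefore
$$
\tfrac12\sum_j\phi_j(0)^2P_j+O(T^{-1/(2p)}).
$$
Now average over the fields, using $|\langle s_0^z\rangle|\le\frac12$ on resonant configurations. Every such window average of $m_s$ lies within $\varepsilon(T)=Ce^{-c\sqrt{\ln T}}$ of a number $M_T$ that depends neither on $\Delta$ nor on the window.

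To identify $M_T$, set $\Delta=0$ and let $\bar m(T)$ be the average of $m_s$ over $[0,T]$. Both $\bar m(T)$ and $\bar m(T^2)$ are within $\varepsilon(T)$ of $M_T$. Summing along $T,T^2,T^4,\dots$ gives $|M_T-\bar m(\infty)|\le C\varepsilon(T)$.

In the infinite free chain, simplicity of the spectrum gives $\bar m(\infty)=\frac12\mathbb E\sum_j\phi_j(0)^2P_j$. A shift by $x$ multiplies $P_j$ by $(-1)^x$, so translation invariance yields
$$
\mathbb E\sum_j\phi_j(0)^2P_j^2=\sum_x\mathbb E\sum_j\phi_j(0)^2\phi_j(x)^2(-1)^xP_j
=\sum_x\mathbb E\sum_j\phi_j(-x)^2\phi_j(0)^2P_j=2\bar m(\infty).
$$
Thus $\bar m(\infty)=m_\infty(D)$, which proves (3).

*Positivity.* For every $D>0$ it is known that $\mathbb E\sup_t|\langle y|e^{-iht}|0\rangle|\le Ce^{-c|y|}$ [16]. Squaring and averaging over time shows that
$$
\xi=\sum_y|y|\,\mathbb E\sum_j\phi_j(0)^2\phi_j(y)^2<\infty .
$$
Put $\pi_j=\sum_{x=1}^R\phi_j(x)^2$ and $Q_j=\sum_{x=1}^R(-1)^x\phi_j(x)^2$. Since $|Q_j|\le\pi_j$ and $|P_j-Q_j|\le1-\pi_j$, we have
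$$
|Q_j|=|\pi_jP_j+(1-\pi_j)Q_j-\pi_j(P_j-Q_j)|\le\pi_j|P_j|+2\pi_j(1-\pi_j).
$$
Translation invariance and the Cauchy–Schwarz inequality give $\mathbb E\sum_j\pi_j|P_j|\le R\sqrt{2m_\infty}$ and $\mathbb E\sum_j\pi_j(1-\pi_j)\le\xi$.

Because $D_x=\langle x|h|x\rangle$, we also have $\sum_{x=1}^R(-1)^xD_x=\sum_jE_jQ_j$, with $|E_j|\le1+D$. The left side is a random walk, whose mean absolute value is at least $D\sqrt{R/3}$. Hence, for every $R$,
$$
D\sqrt{R/3}\le(1+D)\left(R\sqrt{2m_\infty}+2\xi\right).
$$
This forces $m_\infty>0$.

## III. Entanglement growth

Proposition 3(ii) makes a non-resonant interval a bottleneck. We measure its effect with norms of Schmidt coefficients, which have also been used to bound Rényi entanglement rates [17].

Fix a cut. For $0\le\theta\le1$, let $\|\psi\|_\theta$ be the $\ell^{2/(1+\theta)}$ norm of the Schmidt coefficients of $\psi$, and let $\|O\|_\theta$ be the induced norm of an operator. Thus $\|O\|_0$ is the usual operator norm. Monotonicity of Rényi entropies and Riesz–Thorin interpolation for Schatten norms give
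$$
S(\psi)\le\frac2\theta\ln\|\psi\|_\theta,\qquad \|O\|_\theta\le\|O\|_0^{1-\theta}\|O\|_1^\theta . \tag{8}
$$

A product operator across the cut satisfies $\|O\|_\theta\le\|O\|_0$. This has two consequences.

- The Dyson series in the bond crossing the cut gives $\|e^{-iHt}\|_1\le e^t$. In particular $S_{\rm ent}(t)\le2t$, which proves (4) for bounded $T$.
- If $O$ acts on only $L$ spins and their ancillas on the right of the cut, expansion in matrix units gives $\|O\|_1\le16^L\|O\|_0$.

Place the cut at the left edge of an interval $\Lambda$. Let $\Pi$ project its ancillas onto the non-resonant configurations. On the range of $\Pi$, define $H_\pm$ separately for each ancilla configuration. For $0\le t\le T$, write
$$
e^{-iHt}\Pi=U_0+U_1,\qquad U_0=e^{-iH_-t}e^{-iH_+t}\Pi .
$$
The operators $H_+$ and $\Pi$ act only on the right of the cut, and $H_-$ extends only $L$ sites beyond it. Therefore $\|U_0\|_1\le16^L$ and $\|U_1\|_1\le e^T+16^L$. The Trotter estimate gives $\|U_1\|_0\le\frac12t^2\|[H_-,H_+]\|\le T^{-2}$.

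Choose $\theta=1/T$. By (8),
$$
\|e^{-iHt}\Pi\|_\theta\le16^{L/T}+C/T\le e^{CL/T}.
$$
A longer time is divided into $\lceil t/T\rceil$ steps. If $\psi=\Pi\psi$ is a product state across the cut, we obtain
$$
S(e^{-iHt}\psi)\le CL\lceil t/T\rceil\qquad\text{for all }t\ge0. \tag{9}
$$

Now tile the right half of the chain by intervals $\Lambda_1,\Lambda_2,\dots$ of $L$ sites. Decompose the state according to the index $i$ of the first non-resonant interval. The weights are conserved and obey $\wp_i\le2^{1-i}$. The corresponding projectors act on the right half only, so the state of the left half is a mixture of the states of these components.

Component $i$ is initially a product state across the left edge of $\Lambda_i$. Moving the cut to that edge changes its entropy by at most $(i-1)L\ln4$. Equation (9) now gives
$$
S_{\rm ent}(t)\le-\sum_i\wp_i\ln\wp_i+\sum_i\wp_i\big[(i-1)L\ln4+CL\lceil t/T\rceil\big]\le CL(1+t/T).
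$$
In a finite chain, the component with no non-resonant interval is given the next index $i$; its entropy is at most $iL\ln4$ by dimension counting. This proves (4).

## IV. Comparison with numerical results

The fits of Ref. [1] separate a regime with decaying $m_s$ from one with a plateau, and describe $S_{\rm ent}$ by power laws over much of the accessible range. Theorem 1 settles what happens at fixed $D$ as $\Delta\to0$, on every time scale that is polynomial in $1/\Delta$. The averaged magnetization does not decay, its plateau tends to the value (2), and $S_{\rm ent}$ cannot sustain a power law. In particular, the Néel order does not melt at the golden-rule time $\Delta^{-2}$ or at any higher order.

The theorem also limits what a plateau can show. Avalanche arguments predict eventual thermalization when the single-particle localization length is large [18], as it is at small $D$. If that prediction is correct, the melting is invisible at every order in $\Delta$.

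There is no conflict with Ref. [4], which attributes the failure of localization to degenerate spectral towers at strong coupling. Our expansion starts from the Anderson modes. By Theorem 2, their energies have no resonances of any fixed order in most intervals.

## V. Conclusions

We have proved that the Néel plateau and the logarithmic bound on entanglement hold in the infinite chain (1) beyond all orders in $\Delta$, for binary disorder of any strength. The existence of an MBL phase at fixed $\Delta\ne0$ and infinite time remains open, and we do not determine a phase boundary or a critical exponent. Our constants are not explicit, so the result makes no numerical prediction at a particular value of $\Delta$.

## Appendix

Throughout Appendices A–C, $\ell$ is a large integer and $\Sigma=[-1-D,1+D]$.

### A. Single-particle localization

This section adapts standard arguments. We use the following large-deviation theorem [19]. The Lyapunov exponent $\gamma(E)$ is continuous and positive. For each $\varepsilon>0$ there is $\eta>0$ such that, uniformly for $E$ in a compact set and for long intervals $I$,
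$$
\mathbb P\Big(\big|\ln|\det(2h_I-2E)|-\gamma(E)|I|\big|\ge\varepsilon|I|\Big)\le e^{-\eta|I|}.
$$

Let $G_I(E)=(h_I-E)^{-1}$. Up to a factor $\pm2$, the entry $G_I(E;x,y)$ with $x\le y$ is the product of the determinants to the left of $x$ and to the right of $y$, divided by the determinant of $I$. Apply the theorem to long subintervals and the trivial exponential bound to short ones.

With $\gamma_0$ the minimum of $\gamma$ on a compact neighborhood $\Sigma'$ of $\Sigma$, we obtain the following. For each $\varepsilon>0$ there is $\eta>0$ such that, for $|I|=\ell$ and fixed $E\in\Sigma'$,
$$
|G_I(E;x,y)|\le e^{\varepsilon\ell-\gamma_0|x-y|}\quad\text{for all }x,y\in I \tag{A1}
$$
with probability at least $1-e^{-\eta\ell}$.

Let $\eta_1$ correspond to $\varepsilon=\gamma_0/6$. Put $\mu=\min(\gamma_0/7,\eta_1/8)$ and $a=e^{-\mu\ell}$. Call $E\in\Sigma$ *singular* for $I$ if it is an eigenvalue of $h_I$, or if $|G_I(E;x,y)|>a$ for some $|x-y|\ge\ell/3$. Call $\Lambda$ *good* if the singular sets of any two disjoint subintervals of $\ell$ sites are at distance at least $a$. Subintervals of a good interval are good.

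**Lemma 4.** *An interval of $L$ sites is good with probability at least $1-L^2e^{-c\ell}$.*

*Proof.* We pass from fixed to variable energy as in Ref. [20]. Let $\mathcal B\subset\Sigma'$ be the set where $|G_I(E;x,y)|>a/2$ for some $|x-y|\ge\ell/3$. By (A1) its expected measure is at most $Ca^8$. Its measure is therefore at most $a^7$, except with probability $Ca$.

Suppose that a singular $E$ is farther than $a^2$ from the spectrum of $h_I$. Then $\|\partial_EG_I\|\le4a^{-4}$ nearby, so $\mathcal B$ contains an interval of length $a^5/4$. This is a contradiction. All singular energies thus lie within $a^2$ of the spectrum.

For disjoint $I$ and $I'$, apply (A1) to $I'$ with $\varepsilon=\mu/2$ at the $\ell$ eigenvalues of $h_I$, which are independent of the fields in $I'$. The two spectra are at least $3a$ apart, except with probability $e^{-c\ell}$. A union bound finishes the proof. ∎

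**Lemma 5.** *Let $\Lambda$ be good and contain at least $\ell$ sites. Let $\phi$ be a normalized eigenfunction of $h_\Lambda$ with center $x$. Then:*

*(i) $|\phi(y)|\le e^{-\mu(|y-x|-2\ell)}$. In particular, $|\phi(x)|\ge(7\ell)^{-1/2}$.*

*(ii) If $r\ge x+\ell$ and $y\ge r+i\ell$ for an integer $i\geq 0$, then $|\phi(y)|\le e^{-\mu i\ell}\max_{z\ge r}|\phi(z)|$.*

*(iii) The eigenvalues of $h_\Lambda$ are separated by at least $\sigma=e^{-C_0\ell}$, where $C_0\ge\mu$ depends only on $D$.*

*Proof.* For $y\in\Lambda$, choose an interval $I(y)\subset\Lambda$ of $\ell$ sites containing $y$. Choose it so that each of its ends is either an end of $\Lambda$ or at least $\ell/3$ from $y$. If the energy $E$ of $\phi$ is not singular for $I(y)$, the resolvent formula gives
$$
|\phi(y)|\le a\max_{|z-y|\le\ell}|\phi(z)|.
$$
Hence $E$ is singular for $I(x)$. By goodness it is not singular for $I(y)$ when $|y-x|\ge2\ell$. Iteration gives (i) and (ii).

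For (iii), let $(E',\phi')$ be another eigenpair. If the two centers are at least $2\ell$ apart, goodness gives $|E-E'|\ge a$. Otherwise we use a Wronskian argument as in Ref. [13]. Green's identity gives
$$
|\phi(x)\phi'(x+1)-\phi(x+1)\phi'(x)|\le2|E-E'|.
$$
The function $\chi=\phi'-[\phi'(x)/\phi(x)]\phi$ thus has $\chi(x)=0$ and $|\chi(x+1)|\le C\sqrt\ell\,|E-E'|$. It solves $(h_\Lambda-E)\chi=(E'-E)\phi'$.

The recursion bounds $\chi$ by $e^{C\ell}|E-E'|$ within distance $5\ell$ of $x$. Outside that range its norm is exponentially small by (i). Since $\|\chi\|\ge\langle\phi',\chi\rangle=1$, the claim follows. ∎

### B. Transfer matrices at several energies

The matrix
$$
M(E,v)=\begin{pmatrix}2(E-v)&-1\\1&0\end{pmatrix}
$$
maps $(\psi(x),\psi(x+1))$ to $(\psi(x-1),\psi(x))$ when $D_x=v$. Given energies $E_1,\dots,E_m$, let $\mathcal M(v)=\bigotimes_jM(E_j,v)$ act on $\mathcal V=(\mathbb R^2)^{\otimes m}$. For a word $\mathbf v\in\{\pm D\}^k$, put $\mathcal M_{\mathbf v}=\mathcal M(v_1)\cdots\mathcal M(v_k)$.

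The next lemma uses the observation, familiar from the work of Goldsheid and Margulis [21], that two values of the potential generate algebraically a whole unipotent group.

**Lemma 6.** *Let $k=3\cdot2^m$. There are $c,N>0$, depending only on $D$ and $m$, such that for all $E_j\in\Sigma$ and $\Phi,u\in\mathcal V$,*
$$
\max_{\mathbf v}|\langle\Phi,\mathcal M_{\mathbf v}u\rangle|\ge c\,\|\Phi\|\,\|u\|\prod_{i<j}|E_i-E_j|^N .
$$

*Proof.* Let the energies be distinct and $u\ne0$. Let $\mathcal W_i$ be the span of $\mathcal M_{\mathbf v}u$ over words of length $i$. Then $\mathcal W_{i+1}=\mathcal M(D)\mathcal W_i+\mathcal M(-D)\mathcal W_i$, so the dimension never decreases.

Let $e=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$, $f=e^{\mathsf T}$ and $z=[e,f]$. Write $e_j,f_j,z_j$ for their action on factor $j$, and put $\hat e=\sum_je_j$ and $\mathcal M=\mathcal M(D)$.

If the dimension does not grow at step $i+1$, then $\mathcal W_{i+1}=\mathcal M\mathcal W_i=\mathcal M(-D)\mathcal W_i$. This space is invariant under $\mathcal M(-D)\mathcal M^{-1}=\exp(4D\hat e)$. It is then invariant under $\hat e$, because the logarithm of a unipotent matrix is a polynomial in that matrix.

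Suppose that the dimension does not grow in three consecutive steps. The middle one of the three resulting spaces is invariant under $\hat e$ and under
$$
\mathcal M^{-1}\hat e\mathcal M=-\sum_jf_j,\qquad 
\mathcal M\hat e\mathcal M^{-1}=\sum_j(\lambda_j^2e_j-\lambda_jz_j-f_j),
$$
where $\lambda_j=2(E_j-D)$. Commutators and linear combinations of these operators give first $\sum_j\lambda_je_j$ and then $\sum_j\lambda_jz_j$. Repeated commutators with the latter give $\sum_j\lambda_j^re_j$ and $\sum_j\lambda_j^rf_j$ for all $r$.

The $\lambda_j$ are distinct, so the space is invariant under each $e_j$ and each $f_j$. It is therefore $\mathcal V$. The dimension thus grows at least once in every three steps until it is $2^m$, and $\mathcal W_k=\mathcal V$.

Now restrict to $E_j\in\Sigma$ and $\|\Phi\|=\|u\|=1$. On this compact semialgebraic set, the polynomial $\sum_{\mathbf v}\langle\Phi,\mathcal M_{\mathbf v}u\rangle^2$ vanishes only where $\prod_{i<j}(E_i-E_j)$ does. The Łojasiewicz inequality [22] states that for polynomials $F,G$ on such a set, with $F^{-1}(0)\subset G^{-1}(0)$, one has $|G|^N\le C|F|$ for some $N$ and $C$. This gives the claim. ∎

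### C. Proof of Theorem 2

Take $\Lambda=[1,L]$ and write $h^r=h_{[1,r]}$. It suffices to treat vectors $\kappa$ with a fixed number $m\le n$ of nonzero entries. Step 2 produces a constant $C_1$. After it we choose large integers $K_1,K_2,K_3$, in this order. All these constants depend only on $D$ and $n$.

*Step 1: following eigenvalues.* Let $\ell\le r<r'$, and let $[1,r']$ be good. Suppose that $(E,\phi)$ is an eigenpair of $h^r$ with $w=\phi(r)^2\le\sigma^4$. Extend $\phi$ by zero. Then $(h^{r'}-E)\phi$ has norm $\sqrt w/2$ and is orthogonal to $\phi$.

It follows that $h^{r'}$ has an eigenpair $(E',\phi')$ with $|E'-E|\le\sqrt w/2$. Its other eigenvalues are at least $\sigma/2$ from $E$. Write $\phi=\alpha\phi'+\chi$ with $\chi\perp\phi'$ and $\alpha\ge0$. Then $\|\chi\|\le\sqrt w/\sigma$ and $\alpha^2(E'-E)=-\langle\chi,(h^{r'}-E)\phi\rangle$. Therefore
$$
|E'-E|\le w/\sigma,\qquad\|\phi'-\phi\|\le2\sqrt w/\sigma . \tag{C1}
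$$

Fix $r_0\ge\ell$. Fix $m$ distinct eigenvalues $E_j^{r_0}$ of $h^{r_0}$ by their positions in the ordered spectrum, and fix nonzero integers $\kappa_j$ with $\sum_j|\kappa_j|\le n$. For $r\ge r_0$, let $(E_j^r,\phi_j^r)$ be the eigenpair of $h^r$ whose energy is closest to $E_j^{r_0}$, taking the lower one in a tie. Define
$$
F_r=\sum_j\kappa_jE_j^r,\qquad W_r=\max_j\phi_j^r(r)^2>0 .
$$
These quantities depend only on the fields in $[1,r]$.

Call the data *admissible* if $W_{r_0}\le e^{-K_2\ell}$. For admissible data and good $[1,r]$, (C1) gives $W_r\le4\sigma^{-2}e^{-K_2\ell}$ and shows that the $E_j^r$ are distinct. If $r'>r$ and $[1,r']$ is also good, (C1) applies to the pairs $(E_j^r,\phi_j^r)$ and $(E_j^{r'},\phi_j^{r'})$.

*Step 2: one block can break a resonance.* Let the data be admissible, $r\ge r_0$ and $r'=r+K_1\ell$. Fix all fields in $[1,r']$ except the word on the $k$ sites following $r$. Suppose that $[1,r']$ is good for all $2^k$ words. We claim that, for at least one word,
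$$
|F_{r'}|>e^{-C_1\ell}W_r . \tag{C2}
$$

Abbreviate $E_j=E_j^r$, $w_j=\phi_j^r(r)^2$, $W=W_r$ and $d_j=E_j^{r'}-E_j$. By (C1), $|d_j|\le W/\sigma$. Define $g_j$ by
$$
\langle r|(E-h^r)^{-1}|r\rangle=\frac{w_j}{E-E_j}+g_j(E).
$$
For $|E-E_j|\le\sigma/2$ we have $|g_j|\le2/\sigma$ and $|g_j'|\le4/\sigma^2$.

The eigenfunction $\psi=\phi_j^{r'}$ solves $(E_j^{r'}-h^r)\psi=\frac12\psi(r+1)|r\rangle$ on $[1,r]$. Separating its component along $\phi_j^r$ gives the exact relation
$$
d_j\big[2\psi(r)-g_j(E_j^{r'})\psi(r+1)\big]=w_j\psi(r+1). \tag{C3}
$$
The vector $(\psi(r),\psi(r+1))$ is a nonzero multiple of $u(E_j^{r'})$, where
$$
u(E)=M(E,D_{r+1})\cdots M(E,D_{r'})\begin{pmatrix}1\\0\end{pmatrix}.
$$

Set $u_j=u(E_j)/\|u(E_j)\|$. For $u=(u^{(1)},u^{(2)})$, define the linear form $\beta_j(u)=2u^{(1)}-g_j(E_j)u^{(2)}$, whose norm is at most $3/\sigma$. Both $\|u(E)\|^{-1}$ and $\|\partial_Eu(E)\|$ are at most $e^{C'\ell}$, where $C'$ denotes constants that may depend on $K_1$ but not on $K_2$. Replacing $E_j^{r'}$ by $E_j$ inside $u$ and $g_j$ in (C3) therefore gives
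$$
d_j\beta_j(u_j)=w_ju_j^{(2)}+O(e^{C'\ell}W^2). \tag{C4}
$$

Consider the multilinear form
$$
\Phi(u_1,\dots,u_m)=F_r\prod_j\beta_j(u_j)+\sum_j\kappa_jw_ju_j^{(2)}\prod_{i\ne j}\beta_i(u_i).
$$
Its coefficients do not depend on the word. Since $F_{r'}=F_r+\sum_j\kappa_jd_j$, (C4) implies, at the vectors $u_j$ defined above,
$$
|\Phi(u_1,\dots,u_m)|\le(3/\sigma)^m|F_{r'}|+e^{C'\ell}W^2. \tag{C5}
$$

To bound the norm of $\Phi$ from below, choose $j$ with $w_j=W$. Insert $(g_j(E_j)/2,1)$ in slot $j$ and $(1,0)$ in the other slots. The value is $2^{m-1}\kappa_jW$, so $\|\Phi\|\ge\sigma W/2$.

We have $\bigotimes_ju(E_j)=\mathcal M_{\mathbf v}\tilde u$, where $\mathbf v$ is the free word and $\tilde u$ does not depend on it. The norm of $\mathcal M_{\mathbf v}$ is bounded by a constant, and the $E_j$ are $\sigma$-separated. By Lemma 6, some word makes the left side of (C5) at least $c\sigma^{Nm^2+1}W$.

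For large $K_2$, the last term of (C5) is less than half of this. We obtain (C2), with $C_1$ independent of $K_1$.

*Step 3: repeated trials.* Put $r_i=r_0+iK_1\ell$ for $i\le\ell$. Let $B_i$ be the event that $[1,r_i]$ is good and
$$
|F_{r_i}|\le e^{-C_1\ell}W_{r_{i-1}}.
$$
It depends only on the fields up to $r_i$. For admissible data, at least one of the $2^k$ words following $r_{i-1}$ violates $B_i$, whatever the other fields are. Either some word violates goodness, or Step 2 applies. Successive conditioning gives
$$
\mathbb P(\text{admissible and }B_1\cap\dots\cap B_\ell)\le(1-2^{-k})^\ell . \tag{C6}
$$

*Step 4: a resonance forces every $B_i$.* Suppose that $\Lambda$ is good. Take $m$ of its eigenpairs $(E_j,\phi_j)$ whose centers lie within $L/2$ of each other. After a reflection if necessary, the rightmost center $x_*$ is at most $3L/4+1$. Set $r_0=x_*+K_3\ell$. If $L\ge C_2\ell^2$ with $C_2$ large, then $r_\ell<L$.

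By Lemma 5(i), the restriction of $\phi_j$ to $[1,r_0]$ is an approximate eigenfunction of $h^{r_0}$, with error at most $Ce^{-\mu(K_3-2)\ell}$. By Lemma 5(iii), it lies within $C\sigma^{-1}e^{-\mu(K_3-2)\ell}$ of a true eigenfunction. For large $K_3$ this defines admissible data with $E_j^L=E_j$. Moreover $\|\phi_j^r-\phi_j\|\le\sigma$ for $r_0\le r\le L$, with suitable signs. In particular, the center of $\phi_j^r$ is within $3\ell$ of that of $\phi_j$.

To the right of $r_{i-1}$, (C1) bounds $|\phi_j^{r_i}|$ by $2\sqrt{W_{r_{i-1}}}/\sigma$. Lemma 5(ii) then gives
$$
W_{r_i}\le4\sigma^{-2}e^{-2\mu(K_1-1)\ell}W_{r_{i-1}}.
$$
Choose $K_1$ so large that this bound and (C1) imply
$$
|F_{r_i}-F_L|\le nW_{r_i}/\sigma\le\tfrac12e^{-C_1\ell}W_{r_{i-1}} .
$$

For the mode centered at $x_*$ we have $|\phi_j^r(x_*)|\ge c/\sqrt\ell$. Running the eigenvalue recursion from the right end gives $|\phi_j^r(x_*)|\le e^{C(r-x_*)}|\phi_j^r(r)|$. Thus $W_{r_{i-1}}\ge e^{-C\ell^2}$ for all $i\le\ell$. After increasing $C_2$, the inequality $|F_L|<e^{-C_2\ell^2}$ therefore implies every $B_i$.

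There are two orientations, at most $L$ values of $x_*$, and at most $(2L+1)^n$ choices of the integer vector at $r_0$. By Lemma 4 and (C6), the probability that $\Lambda$ is not good, or that some combination of the kind allowed in (6) is smaller than $e^{-C_2\ell^2}$, is at most $CL^{n+2}e^{-c\ell}$.

Finally take $\ell=\lfloor\vartheta\sqrt L\rfloor$, with $\vartheta$ so small that $2C_0\vartheta\le1$ and $C_2\vartheta^2\le\min(1,\epsilon)$. Lemma 5 gives (5), and the preceding estimate gives (6). ∎

### D. Proof of Proposition 3

We carry out a Birkhoff normal form to order $q$. Put $\rho=L/(10q)$. Let $\mathcal P_l$ be the span of the even monomials in $a_j,a_j^\dagger$ that have at most $4l$ factors and whose centers lie within $l\rho$ of each other. Even monomials with no common mode commute, so $[\mathcal P_l,\mathcal P_{l'}]\subset\mathcal P_{l+l'}$.

In each term $s_x^zs_{x+1}^z$, discard the modes centered farther than $\rho/2$ from $x$, and take the Hermitian part. By (L), this gives $V'\in\mathcal P_1$ with $\|V-V'\|\le CL\delta$.

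*The homological equation.* Let $X\in\mathcal P_l$ be Hermitian, with $l\le q$. Decompose it as $X=\sum_\kappa X_\kappa$, where $[n_j,X_\kappa]=\kappa_jX_\kappa$. Each $X_\kappa$ belongs to $\mathcal P_l$. It is a Fourier coefficient of $X$ under conjugation by $\exp(i\sum_j\varphi_jn_j)$, so $\|X_\kappa\|\le\|X\|$. The anti-Hermitian operator
$$
A=\sum_{\kappa\ne0}\frac{X_\kappa}{\sum_j\kappa_jE_j}\in\mathcal P_l
$$
solves $X+[A,H_0]=X_0$. By (6), $\|A\|\le B\|X\|$ with $B=(2L+1)^{4q}e^{\epsilon L}$. The operator $X_0$ is a linear combination of products of the $n_j$.

*The expansion.* Let $A(z)=\sum_{l=1}^qz^lA_l$. The coefficient of $z^l$ in
$$
e^{A(z)}(H_0+zV')e^{-A(z)}
$$
is $[A_l,H_0]+X^{(l)}$. Here $X^{(l)}\in\mathcal P_l$ is Hermitian and is determined by $A_1,\dots,A_{l-1}$. Choose $A_l$ successively by the homological equation.

Start with $z_0=1$, and suppose that $\sum_{i<l}z_{l-1}^i\|A_i\|\le1$ with $z_{l-1}\le1$. Cauchy's estimate gives $\|X^{(l)}\|\le C_*Lz_{l-1}^{-l}$, where $C_*\ge1$ depends only on $D$. The same hypothesis then holds at the next order with $z_l=z_{l-1}/(2C_*LB)$. Our choice of $\epsilon$ gives, for large $T$,
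$$
z_q=(2C_*LB)^{-q}\ge T^{-1/(2p)}.
$$

On the disc $|z|\le z_q$ we have $\|A(z)\|\le1$, and $|\Delta|/z_q\le T^{-1/(2p)}$. Truncating $e^{\pm A(z)}Oe^{\mp A(z)}$ at order $q$ and setting $z=\Delta$ therefore costs at most $C\delta\|O\|$. The unitary $U=e^{-A(\Delta)}$ satisfies $\|U-1\|\le T^{-1/(2p)}$, and
$$
H_\Lambda=UZU^\dagger+R,\qquad\|R\|\le CL\delta,\qquad\|Z\|\le CL. \tag{D1}
$$
Here $Z$ is a real linear combination of products of the $n_j$. The centers in each product lie within $q\rho=L/10$ of each other.

*Locality.* Let $O$ be a polynomial in occupation numbers of modes centered at least $L/3$ from one end of $\Lambda$. The order-$q$ Taylor polynomial of $UOU^\dagger$ contains only modes centered at least $L/3-L/10>L/5$ from that end. By (7), the bond $b$ attached there obeys
$$
\|[UOU^\dagger,b]\|\le C\delta\|O\|. \tag{D2}
$$

For (i), take $\tau_j=Un_jU^\dagger$. It commutes with $H_{\rm l}$, $H_{\rm r}$ and $UZU^\dagger$. Equations (D1) and (D2) give $\|[H,\tau_j]\|\le CL\delta\le T^{-p-3}$.

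For (ii), obtain $Z_-$ from $Z$ by setting $n_j=0$ for every mode centered in the right half of $\Lambda$, and put $Z_+=Z-Z_-$. Both operators have norm at most $CL$. The modes in $Z_-$ are at least $L/3$ from the right end. Every product in $Z_+$ contains a mode from the right half, so its modes are at least $L/3$ from the left end.

Set $X_-=UZ_-U^\dagger$ and $X_+=UZ_+U^\dagger+R$. Since $[Z_-,Z_+]=0$,
$$
[H_-,H_+]=[b_-,UZ_+U^\dagger]+[UZ_-U^\dagger,b_+]+[b_-+X_-,R].
$$
By (D1) and (D2), its norm is at most $CL^2\delta\le T^{-p-3}$. ∎
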